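\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\D{\Delta}
\def\rk{\operatorname{rk}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{note}[theorem]{Remark}

\begin{document}

\begin{center}
\textbf{ON WIENER NORM OF SUBSETS OF $\Z_p$\\ AND RANKS OF RANDOM SUBMATRICES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Abstract.
\end{center}

{\it\small
We prove by elementary linear algebra that the characteristic function of a set
$A\subset\Z_p$, where $p$ is prime and $2\le|A|\le p/2$, has Wiener norm
$\gg\log|A|$. This gives a short proof of the theorem of Konyagin and Shkredov
on sets of medium size, with a bound of the best possible order.}

\bigskip
\section{Introduction}
\bigskip

Let $p$ be a prime, $\Z_p=\Z/p\Z$ and $e_p(u)=\exp(2\pi iu/p)$. The Fourier
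transform and the Wiener norm of a function $f$ on $\Z_p$ are
$$\hat f(\gamma)=\frac1p\sum_{x\in\Z_p}f(x)e_p(x\gamma),\qquad
\|f\|_A=\sum_{\gamma\in\Z_p}|\hat f(\gamma)|.$$
We write $\chi_A$ for the characteristic function of $A\subset\Z_p$ and ask how
small $\|\chi_A\|_A$ can be.

Fourier inversion gives $\max|f|\le\|f\|_A$, so every nonempty $A$ satisfies
\begin{equation}\label{trivial}
\|\chi_A\|_A\ge1.
\end{equation}
Passing to the complement changes the norm by at most $1$, and the natural range
is therefore $2\le|A|\le p/2$. The Littlewood conjecture modulo a prime asserts
that in this range
\begin{equation}\label{conj}
\|\chi_A\|_A\gg\log|A|.
\end{equation}
Arithmetic progressions attain this order. Littlewood's original conjecture, for
sets of integers, was settled by Konyagin \cite{Kon} and by McGehee, Pigno and
Smith \cite{MGPS}.

For $p\ll|A|\le p/2$, Green and Konyagin \cite{GK} obtained the lower bound
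$(\log p)^{1/3-o(1)}$, and Sanders \cite{Sanders} raised the exponent to
$1/2-o(1)$. Konyagin and Shkredov treated sparser sets in \cite{KS1} and
\cite{KS2}, where they proved the following two theorems respectively.

\begin{theorem}\label{small}
Inequality (\ref{conj}) holds whenever
$$2\le|A|\le\exp\left((\log p/\log\log p)^{1/3}\right).$$
\end{theorem}

\begin{theorem}\label{medium}
If $\exp\left((\log p/\log\log p)^{1/3}\right)\le|A|\le p/3$, then
$$\|\chi_A\|_A\gg(\log(p/|A|))^{1/3}(\log\log(p/|A|))^{-1+o(1)}.$$
\end{theorem}

Their proof of Theorem~\ref{medium} combines the Balog--Szemer\'edi--Gowers
theorem, Sanders' bounds in Freiman's theorem, geometry of numbers, estimates
for higher energies and the inequality of \cite{MGPS}. Gabdullin \cite{Gab}
extended that proof to functions whose nonzero values have modulus at least $1$.
For sets of arbitrary size up to $p/2$, Schoen \cite{Schoen} obtained the bound
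$(\log|A|)^{1/16-o(1)}$, and Sanders' quantitative idempotent theorem
\cite{Sanders_Cohen} gives $(\log|A|)^{1/4-o(1)}$.

The aim of this note is a simple proof of Theorem~\ref{medium}. The argument uses
none of the results above, and it gives (\ref{conj}) in the whole range, which
to our knowledge was open.

\begin{theorem}\label{main}
For every prime $p$ and every $A\subset\Z_p$ with $2\le|A|\le p/2$,
$$\|\chi_A\|_A\ge10^{-6}\log|A|.$$
\end{theorem}

Theorem~\ref{medium} follows at once. Under its hypotheses $|A|\ge2$, and
$u=\log(p/|A|)$ lies in $[\log3,\log p]$. The function $t/\log t$ is at least
$e$ for $t>1$, bounded on $[\log3,e]$ and increasing for $t\ge e$. Hence
$$\|\chi_A\|_A\gg\log|A|\ge\left(\frac{\log p}{\log\log p}\right)^{1/3}
\gg\left(\frac u{\log u}\right)^{1/3}.$$
This is Theorem~\ref{medium} with $-1+o(1)$ improved to $-1/3$.

\bigskip

We work with the expected rank of a random $k\times k$ submatrix of
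$(\chi_A(x-y))$. Each dyadic range of $k$ in which this rank is $\gg k$
contributes $\gg1$ to the Wiener norm (Section~\ref{sec_det}). If the rank is
much smaller than $k$, then the whole matrix is close to one of rank at most $k$
(Section~\ref{sec_approx}), and for $p/|A|\le k\le p/2$ this is impossible
(Section~\ref{sec_circ}).

Several ingredients come from earlier work. Alsalem \cite{Als} recently used
the integral (\ref{integral}) below to split the $L^1$--norm into scales in
Littlewood's problem on $\Z$. He bounds each scale from below by means of outer
functions and the ordering of the integers; we use integrality of minors instead.
Similar quantities, and an approach to Littlewood's problem through finite
Toeplitz matrices, were studied before by Kleme\v s \cite{Klemes}.
Lemma~\ref{approx} is a variant of the analysis of the rank test of Krauthgamer
and Sasson \cite{KrS}. In Lemma~\ref{circ} we use a plurality vote, as in Blum,
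Luby and Rubinfeld \cite{BLR}, and compare a matrix with its diagonal shifts, as
in the theory of displacement rank \cite{KKM}.

\bigskip
\section{Comparison of Wiener norm with ranks}\label{sec_det}
\bigskip

To a function $f$ on $\Z_p$ we attach the circulant matrix
$T_f=(f(x-y))_{x,y\in\Z_p}$. The characters form an orthogonal basis of
eigenvectors of $T_f$, and the eigenvalues are $p\hat f(\gamma)$,
$\gamma\in\Z_p$.

Fix $A\subset\Z_p$ and put $T=T_{\chi_A}$. Let $x_1,x_2,\dots,y_1,y_2,\dots$ be
independent uniformly distributed elements of $\Z_p$. For $i,j\ge0$ define
$$B_{i,j}=\bigl(T(x_s,y_t)\bigr)_{1\le s\le i,\ 1\le t\le j}\,,\qquad
r(i,j)=\E\rk B_{i,j}.$$
The function $r$ is nondecreasing in each variable, and $r(i,0)=r(0,j)=0$.

\begin{lemma}\label{ranks}
We have
$$\sum_{k=1}^\infty\frac{r(k,k)}{k(k+1)}\le\frac\pi{\log2}\,\|\chi_A\|_A.$$
\end{lemma}

{\bf Proof.} For a real square matrix $M$ let $S_m(M)$ be the sum of the squares
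of its $m\times m$ minors, with $S_0(M)=1$. By the Cauchy--Binet formula,
$S_m(M)$ is the sum of the principal $m\times m$ minors of $M^*M$, that is, the
$m$th elementary symmetric function of the eigenvalues $\lambda_s\ge0$ of $M^*M$.
Thus
\begin{equation}\label{CB}
\sum_{m\ge0}t^mS_m(M)=\prod_s(1+t\lambda_s).
\end{equation}

Let $B=B_{k,k}$ and $\rho=\rk B$. The product of the $\rho$ nonzero eigenvalues
of $B^*B$ equals $S_\rho(B)$, which is a positive integer. Since
$1+\lambda\ge2\sqrt\lambda$, formula (\ref{CB}) gives
$$2^{\rk B}\le\sum_{m\ge0}S_m(B).$$

A given $m\times m$ minor of $B$ vanishes if there is a repetition among its $m$
points $x_s$ or among its $m$ points $y_t$. Otherwise it is, up to sign, the minor
of $T$ indexed by these two sets of points. Each pair of $m$--element sets occurs
with probability $(m!/p^m)^2$. Therefore
$$\E S_m(B)=\binom km^2\left(\frac{m!}{p^m}\right)^2S_m(T)
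\le\left(\frac kp\right)^{2m}S_m(T).$$
The eigenvalues of $T^*T$ are $p^2|\hat\chi_A(\gamma)|^2$. By Jensen's inequality
and (\ref{CB}),
\begin{equation}\label{one_scale}
2^{r(k,k)}\le\E\,2^{\rk B}\le\sum_{m\ge0}\left(\frac kp\right)^{2m}S_m(T)
=\prod_{\gamma\in\Z_p}\left(1+k^2|\hat\chi_A(\gamma)|^2\right).
\end{equation}

Finally, $\int_k^{k+1}u^{-2}du=1/(k(k+1))$, so for $a\ge0$ integration by parts
gives
\begin{equation}\label{integral}
\sum_{k=1}^\infty\frac{\log(1+k^2a^2)}{k(k+1)}
\le\int_0^\infty\frac{\log(1+u^2a^2)}{u^2}\,du
=\int_0^\infty\frac{2a^2\,du}{1+u^2a^2}=\pi a.
\end{equation}
It remains to take logarithms in (\ref{one_scale}), divide by $k(k+1)$ and sum
over $k$.
$\hfill\Box$

\bigskip
\section{Approximation by a matrix of small rank}\label{sec_approx}
\bigskip

From now on $\delta=10^{-4}$. For $k\in\N$, call a matrix $M$ indexed by
$\Z_p\times\Z_p$ {\it $k$--approximable} if there are a rational $p\times p$
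matrix $L$ of rank at most $k$ and a set $\Omega\subset\Z_p$ such that
\begin{equation}\label{def_approx}
|\Omega|\ge(1-\delta)p,\qquad
|\{(x,y)\in\Omega^2:\,M(x,y)\ne L(x,y)\}|\le\frac{\delta p^2}k.
\end{equation}

\begin{lemma}\label{approx}
If $r(k,k)\le\delta k/3$, then $T$ is $k$--approximable.
\end{lemma}

{\bf Proof.} Take $0\le i,j<k$ and put $B=B_{i,j}$. For $x,y\in\Z_p$ consider the
row $u_x=(T(x,y_t))_{t\le j}$ and the column $v_y=(T(x_s,y))_{s\le i}$. Let $X$
be the set of $x$ for which $u_x$ is not in the row space of $B$, and let $Y$ be
the set of $y$ for which $v_y$ is not in the column space of $B$. For $x\notin X$
and $y\notin Y$ choose rational vectors $a_x$, $b_y$ with $u_x=a_xB$ and
$v_y=Bb_y$. For the other $x$ and $y$ put $a_x=0$, $b_y=0$. The matrix
$$L(x,y)=a_xBb_y$$
has rank at most $k$ (if $ij=0$, then $L=0$). Let $Z$ be the set of pairs $(x,y)$
with $x\notin X$, $y\notin Y$ and $T(x,y)\ne L(x,y)$.

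Adjoining the row $u_x$ to $B$ raises the rank by $\chi_X(x)$, and adjoining the
column $v_y$ raises it by $\chi_Y(y)$. Adjoining both, we get
$$\rk\begin{pmatrix}B&v_y\\u_x&T(x,y)\end{pmatrix}
=\rk B+\chi_X(x)+\chi_Y(y)+\chi_Z(x,y).$$
Indeed, if $x\in X$, then the last row is not in the span of the others, and if
$y\in Y$, then the same is true of the last column. In the remaining case row and
column operations replace $u_x$ and $v_y$ by zeros and the corner entry by
$T(x,y)-L(x,y)$.

The points $x_{i+1}$, $y_{j+1}$ are independent of those which determine $X$, $Y$
and $Z$. Substituting them for $x$, $y$ and taking expectations, we find
\begin{align*}
\E|X|/p&=r(i+1,j)-r(i,j),\\
\E|Y|/p&=r(i,j+1)-r(i,j),\\
\E|Z|/p^2&=r(i+1,j+1)-r(i+1,j)-r(i,j+1)+r(i,j).
\end{align*}
The sums of these expressions over $0\le i,j<k$ telescope. The first two sums are
at most $k\,r(k,k)$, and the third equals $r(k,k)$. Hence for one of the $k^2$
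pairs $(i,j)$ and some choice of the random points
$$\frac{|X|+|Y|}p+\frac{k|Z|}{p^2}\le\frac{3r(k,k)}k\le\delta.$$
Then $L$ and $\Omega=\Z_p\setminus(X\cup Y)$ satisfy (\ref{def_approx}) with
$M=T$.
$\hfill\Box$

\bigskip
\section{Structure of approximable circulant matrices}\label{sec_circ}
\bigskip

The next lemma is the only place where the primality of $p$ matters.

\begin{lemma}\label{circ}
Let $p\ge5$, $1\le k\le p/2$ and $f:\Z_p\to\Q$. If $T_f$ is $k$--approximable,
then $f$ is constant outside a set of fewer than $p/k$ points.
\end{lemma}

{\bf Proof.} Take $L$ and $\Omega$ satisfying (\ref{def_approx}) with $M=T_f$.
For $z\in\Z_p$ the diagonal $\{(x,y)\in\Omega^2:\,x-y=z\}$ has between
$(1-2\delta)p$ and $p$ elements. Let $g(z)$ be a most frequent value of $L$ on
this diagonal. Any other value occurs there at most $p/2$ times. Put $R=L-T_g$.
For $W\subset\Omega$ let $N(W)$ be the number of nonzero entries in the
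$W\times W$ submatrix of $R$, and let $\D(W)$ be the largest number of them in
one row or column. On each diagonal $L$ takes the value $g(z)$ at least as often
as the value $f(z)$, so
\begin{equation}\label{N_start}
N(\Omega)\le\delta p^2/k.
\end{equation}
If $f(z)\ne g(z)$, then at every point of the corresponding diagonal $L$ differs
from $T_f$ or from $T_g$. By (\ref{def_approx}) and (\ref{N_start}), the number of
such $z$ is at most
$$\frac{2\delta p^2/k}{(1-2\delta)p}<\frac pk.$$
Thus it suffices to prove that $g$ is constant.

\bigskip

First we show that
\begin{equation}\label{heavy}
N(W)\le32k\D(W)^2\qquad\mbox{if }W\subset\Omega,\ |W|\ge7p/8.
\end{equation}
Write $\D=\D(W)$. For $h\in\Z_p$ and $x,y\in W\cap(W-h)$ put
$$D_h(x,y)=L(x,y)-L(x+h,y+h)=R(x,y)-R(x+h,y+h).$$
By the first expression, $\rk D_h\le2k$. By the second, each row and each column
of $D_h$ has at most $2\D$ nonzero entries. All rows of $D_h$ are spanned by at
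most $2k$ of them, so $D_h$ has at most $4k\D$ nonzero columns, and hence at most
$8k\D^2$ nonzero entries.

On the other hand, let $(x,y)\in W^2$ and $R(x,y)\ne0$. There are at most $p/4$
values of $h$ with $(x+h,y+h)\notin W^2$. Since $L(x,y)\ne g(x-y)$, at most $p/2$
of the other values satisfy $L(x+h,y+h)=L(x,y)$. So $D_h(x,y)$ is defined and
nonzero for at least $p/4$ values of $h$. Counting the nonzero entries of all the
$D_h$ in these two ways gives $N(W)p/4\le8k\D^2p$, which is (\ref{heavy}).

\bigskip

Now start with $W=\Omega$. As long as $N(W)>0$ and $|W|\ge7p/8$, delete from $W$
the index of a row or column with $\D(W)$ nonzero entries. This lowers $N(W)$ by
at least $\D(W)$, and so, by (\ref{heavy}), it lowers $\sqrt{N(W)}$ by at least
$$\frac{\D(W)}{2\sqrt{N(W)}}\ge\frac1{\sqrt{128k}}.$$
By (\ref{N_start}), there are at most $p\sqrt{128\delta}$ deletions. Since
$\delta+\sqrt{128\delta}<1/8$, the final set $W$ has more than $7p/8$ elements,
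and therefore $N(W)=0$.

Thus $T_g$ coincides with $L$ after the removal of at most $p/8$ rows and at most
$p/8$ columns. It follows that
$$\rk T_g\le k+p/4\le3p/4<p-1.$$
At least two of the eigenvalues $p\hat g(\gamma)$ vanish, so $\hat g(\gamma)=0$
for some $\gamma\ne0$. This means that the rational polynomial
$\sum_{z=0}^{p-1}g(z)t^z$ vanishes at a primitive $p$th root of unity. The
minimal polynomial of such a root over $\Q$ is $1+t+\dots+t^{p-1}$, and hence
$g$ is constant.
$\hfill\Box$

\bigskip
\section{Proof of Theorem~\ref{main}}
\bigskip

Put $n=|A|\le p/2$. In view of (\ref{trivial}) we may assume that $n\ge16$. Let
$$a=\lceil p/n\rceil,\qquad b=\lfloor p/2\rfloor,\qquad a\le k\le b.$$
The function $\chi_A$ differs from every constant in at least $n\ge p/k$ points.
By Lemma~\ref{circ}, the matrix $T$ is not $k$--approximable. By
Lemma~\ref{approx}, $r(k,k)>\delta k/3$. Since $a+1\le2p/n$ and $b+2\ge p/2$,
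Lemma~\ref{ranks} gives
$$\frac\pi{\log2}\,\|\chi_A\|_A\ge\frac\delta3\sum_{k=a}^b\frac1{k+1}
\ge\frac\delta3\log\frac{b+2}{a+1}\ge\frac\delta3\log\frac n4
\ge\frac\delta6\log n.$$
As $\delta\log2/(6\pi)>10^{-6}$, this proves Theorem~\ref{main}, and with it
Theorem~\ref{medium}.
$\hfill\Box$

\begin{note}
Littlewood's inequality for sets of integers was not used. It follows from
Theorem~\ref{main}: if a fixed finite set $A\subset\Z$ is reduced modulo $p$ and
$p\to\infty$, then the Wiener norms are Riemann sums converging to
$\int_0^1|\sum_{x\in A}\exp(2\pi ixu)|\,du$.
\end{note}

\end{document}
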